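# MAXIMUM LIKELIHOOD IN POISSON INVERSE PROBLEMS: A UNIVERSAL LOCAL LIMIT LAW

Claude

*Autonomous unpublished manuscript*

We find the asymptotic distribution of the unpenalized nonparametric maximum likelihood estimator in Poisson inverse problems and mixture models, in any dimension $d$, for elliptic operators with a bounded kernel and degree of ill-posedness $\nu$. Magnified by the factor $t^{1/(2\nu+d)}$ around a point of positive intensity, where $t$ is the observation time, the estimator converges in law to a stationary singular random measure. This measure solves an obstacle problem driven by white noise, and it depends on the operator only through its principal symbol at the point. For periodic problems we also show that smoothing the estimator reproduces the wavelet–vaguelette estimator to first order, and so attains the optimal pointwise rate for every smoothness. As applications, we prove the pointwise limit theorem for the maximum likelihood estimator of a $k$-monotone density for all $k$, and Groeneboom's deconvolution conjecture for a class of kernels with one jump.

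**1. Introduction.** This article concerns the recovery of an intensity $f$ from a Poisson process with intensity $tKf$, where $K$ is a known positive integral operator and $t$ is large. The same analysis applies to a sample of size $t$ from the mixture density $Kf$. Since $K$ has no bounded inverse, the problem is usually regularized. Donoho [5] thresholds the wavelet coefficients of $f$, which are estimated with the vaguelettes $(K^*)^{-1}\psi_\lambda$. Antoniadis and Bigot [1] replace the vaguelettes by a Galerkin scheme and obtain positivity from an information projection. They close by pointing to likelihood methods, whose penalized versions are surveyed in [11].

The most direct positive estimator maximizes the likelihood over all nonnegative measures. It has no tuning parameter, needs no inversion of $K$, and is the target of the EM algorithm of Shepp and Vardi [17]. It is also known to break up into spikes [13, 15]. Consistency, Hellinger rates and the behavior of certain smooth functionals have been studied in some generality [14, 19]. These results say little about the estimator near a given point. One would like to know the scale at which it breaks up, the law of the resulting pattern, and whether the information lost to the spikes can be recovered.

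Local limit laws are known in special one-dimensional models, notably for monotone densities [16], convex densities [9], exponential deconvolution [12] and interval censoring [8, 10]. Groeneboom and Wellner [10] derived a Chernoff limit for deconvolution with a decreasing kernel under an unproved working hypothesis. Such a limit was established in [21] for a different, isotonized estimator. Balabdaoui and Wellner [4] derived the limit for $k$-monotone densities from a conjecture on Hermite spline interpolation, which was later found to be false in the form stated [3]. To our knowledge both problems have remained open, and no local limit law has been available for noninteger $\nu$ or for elliptic operators in dimension $d\geq2$.

We prove one theorem that covers all dimensions and all orders $\nu>d$, together with the jump kernels for which $\nu=d=1$. The intensity has to be continuous and positive near the point under study, and may be an arbitrary finite measure elsewhere. The proof reads the likelihood equations as an obstacle problem. An energy inequality carries consistency down through the scales to $t^{-1/(2\nu+d)}$, and a Liouville theorem identifies the limit. This strategy comes from elliptic regularity theory, and in particular from its large-scale versions in homogenization [2] and optimal matching [7]. The identification of a statistical limit through uniqueness for its optimality conditions follows [9].

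Section 2 states the assumptions, and Section 3 describes the limit. The main theorem is given in Section 4. Section 5 treats the smoothed estimator in the periodic setting of [1], and Section 6 returns to the two problems above. All proofs are collected in the Appendix.

**2. Preliminaries and notation.** Let $E$ be an open or closed subset of $\mathbb R^d$, or the torus $\mathbb T^d$. Let $K(y,x)\ge0$ be a Borel kernel on $E\times E$ with $\int K(y,x)\,dy=1$. For measures $m$ and $r$ write
$$Km(y)=\int K(y,x)\,m(dx),\qquad K^*r(x)=\int K(y,x)\,r(dy).$$
We identify an absolutely continuous measure with its density. The unknown $f$ is a finite measure, and $h=Kf$. We observe $Y=G/t$, where $G$ is a Poisson process with intensity $th$. All results and proofs also apply when $f$ is a probability measure, $t=n$, and $Y$ is the empirical measure of $n$ independent observations from $h$.

The maximum likelihood estimator $\hat f$ is any measurably chosen maximizer of
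$$L(m)=\int\log Km\,dY-m(E)$$
over finite measures $m\geq0$. We put $\hat h=K\hat f$.

Fix a point $x_0$ and open balls $O_1\subsetneq O_2\subsetneq O\subset E$ centered at $x_0$. We assume the following.

(a) For each $y$, the function $K(y,\cdot)$ is bounded, upper semicontinuous, continuous at every $x\ne y$, and vanishes at infinity in $E$. The operator $K$ is injective on finite measures.

(b) On $O\times O$, $K$ is the kernel of a classical elliptic pseudodifferential operator of order $-\nu$. In the *continuous case*, $\nu>d$ and $K$ is continuous on $O\times O$. In the *jump case*, $\nu=d=1$, $K$ is smooth up to the diagonal from both sides, and its value on the diagonal is the larger of the two limits. One of these two cases holds.

(c) For every multi-index $\alpha$,
$$|\partial_y^\alpha K(y,x)|\le C_\alpha\quad(y\in O_1,\ x\notin O_2),\qquad|\partial_x^\alpha K(y,x)|\le C_\alpha h(y)\quad(x\in O_1,\ y\notin O_2).$$

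(d) On $O$, the measure $f$ has a continuous density, and $f$ and $h$ are bounded away from zero.

We write the principal symbol of $K$ at $x_0$ as $1/p(\zeta)$. Thus $p$ is positively homogeneous of degree $\nu$, and is smooth and nonzero for $\zeta\neq0$. For a convolution, $1/p$ is the leading term of the Fourier transform of the kernel. Examples include convolution with a multiple of $\exp(-|x|)$ on $\mathbb R^d$, for which $\nu=d+1$, and with a gamma density of any shape $\nu\ge1$.

Throughout, $B_R$ is the ball of radius $R$ about the origin, and
$$f_0=f(x_0),\qquad h_0=h(x_0),\qquad\delta=t^{-1/(2\nu+d)},\qquad\beta=\nu+d/2 .$$
The residual measure and its back-projection are
$$r(dy)=dy-Y(dy)/\hat h(y),\qquad u=K^*r .$$
The following lemma collects facts that are essentially classical [13, 14, 19].

LEMMA 2.1. *A maximizer exists, and every maximizer satisfies*
$$u\ge0,\qquad\int u\,d\hat f=0.\tag{2.1}$$
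*In probability as $t\to\infty$, we have $\int u\,df\to0$, $\hat f\to f$ vaguely, and $\hat h\to h$ both in $L^1(E)$ and locally uniformly on $O_1$.*

**3. The limiting obstacle problem.** Let $\dot W$ be standard white noise on $\mathbb R^d$, and let $p(D)$ be the Fourier multiplier with symbol $p$. This operator and its adjoint map test functions to functions of order $|z|^{-d-\nu}$ at infinity. By duality, they act on every function that is integrable against $(1+|z|)^{-d-\nu}$.

We look for a Radon measure $\mu\ge0$, a function $w\in L^2_{\rm loc}$ and a continuous function $U\geq0$ such that
$$p(D)w=\mu-f_0,\qquad h_0\,p(D)^*U=w-\sqrt{h_0}\,\dot W,\qquad\int U\,d\mu=0,\tag{3.1}$$
$$\int_{B_R}(U+w^2)\,dz=o(R^\beta)\qquad\text{as }R\to\infty.\tag{3.2}$$
Condition (3.2) gives the integrability needed in (3.1). The three unknowns are the local versions of $\hat f$, $\hat h-h$ and $u$.

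THEOREM 3.1. *Let $p$, $f_0$ and $h_0$ be as in Section 2. Almost surely, (3.1)–(3.2) has a solution, and the pair $(\mu,w)$ is uniquely determined by $\dot W$. This pair is stationary and ergodic. The measure $\mu$ has mean intensity $f_0$ and is carried by a closed set of Lebesgue measure zero.*

The constants can be removed by scaling. Write $p=p^\circ/\kappa$ with $\kappa>0$, and let $(\mu^\circ,w^\circ)$ be the solution for the symbol $p^\circ$ with $f_0=h_0=1$. Rescale measures in the same way as densities. Then, in law,
$$\mu=f_0\,\mu^\circ(\cdot/\ell),\qquad w=\kappa f_0\,\ell^\nu w^\circ(\cdot/\ell),\qquad\ell^{2\nu+d}=h_0/(\kappa f_0)^2.\tag{3.3}$$

Two one-dimensional cases are familiar. Suppose first that $p^\circ(D)=d/dz$. By (3.1), $z+w^\circ(z)$ is the slope of a convex minorant of $W(z)+z^2/2$ that touches this process on the support of $\mu^\circ$. The support is unbounded in both directions, so this is the greatest convex minorant. Hence $w^\circ(0)$ has the law of $4^{1/3}Z$, where $Z=\arg\min_z\{W(z)+z^2\}$ has Chernoff's distribution [8].

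Suppose next that $p^\circ(D)=(-d/dz)^k$, and write $w_k$ for $w^\circ$. Let $\mathbb Y$ be a $k$-fold primitive of $\dot W+(-z)^k/k!$, and put $H=\mathbb Y+U$. Then
$$H\ge\mathbb Y,\qquad(-1)^kH^{(2k)}\ge0,\qquad\int(H-\mathbb Y)\,dH^{(2k-1)}=0 .$$
Up to normalization, these are the relations that define the "invelope" in [4, 9]. Here (3.2) serves as the condition at infinity.

**4. The local limit law.** Define the magnified estimator and the magnified error by
$$\mu_t(A)=\delta^{-d}\hat f(x_0+\delta A),\qquad w_t(z)=\delta^{-\nu}(\hat h-h)(x_0+\delta z).$$

THEOREM 4.1. *Assume* (a)–(d).

(i) *As $t\to\infty$, $\mu_t$ converges in law to $\mu$ in the vague topology.*

(ii) *Suppose in addition that some differential operator $P$ satisfies $KP\varphi=\varphi$ for all $\varphi\in C_c^\infty(O)$. Then $(\mu_t,w_t,w_t(0))$ converges in law to $(\mu,w,w(0))$, with the topology of $L^2_{\rm loc}$ for the second component. In the continuous case this topology may be replaced by local uniform convergence of all derivatives of order less than $\nu-d$.*

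Positivity alone therefore fixes the resolution $\delta$. This is the usual bandwidth $t^{-1/(2s+2\nu+d)}$ evaluated at smoothness $s=0$. Since $\mu$ is singular with mean $f_0$, the estimator does break up at this scale, however smooth $f$ is.

The additional assumption in (ii) concerns only the centering. In general, distant parts of $E$ multiply $\hat h$ near $x_0$ by a smooth random factor that tends to one. This factor has no effect on (i). In the next two sections we show that it is negligible in (ii) for two further classes of operators.

**5. Smoothing the estimator.** We now take the periodic setting of [1]. For $\psi\in C_c^\infty(\mathbb R^d)$ and small $b$, let $\psi_b=b^{-d}\psi((\cdot-x_0)/b)$.

THEOREM 5.1. *Let $E=\mathbb T^d$, and let $f$ be continuous and positive. Assume that* (b) *holds on the whole torus and that $K$ is an isomorphism from $L^2$ onto $H^\nu$. Then both conclusions of Theorem 4.1 hold at every $x_0$. Moreover, there is $\gamma>\beta$ such that, whenever $b\to0$ and $b/\delta\to\infty$,*
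$$\int\psi_b\,d\hat f=\int(K^*)^{-1}\psi_b\,dY+O_P\big((\delta/b)^\gamma\big),\tag{5.1}$$
$$\sqrt{t\,b^{2\nu+d}}\int\psi_b\,d(\hat f-f)\ \xrightarrow{\ d\ }\ N\big(0,\ h_0\|p(D)^*\psi\|_2^2\big).\tag{5.2}$$

The first term on the right of (5.1) is the unbiased vaguelette estimator. Its standard deviation has order $(\delta/b)^\beta$, so the remainder is negligible at every scale coarser than $\delta$. The estimator $\hat f$ thus delivers the vaguelette coefficients although no vaguelette is computed.

In particular, suppose that $f$ is $s$-Hölder near $x_0$. Take a kernel $\psi$ of order at least $s$ and $b=t^{-1/(2s+2\nu+d)}$. Then
$$\int\psi_b\,d\hat f-f(x_0)=O_P\big(t^{-s/(2s+2\nu+d)}\big)\qquad\text{for every }s>0 .$$
This is the minimax pointwise rate of deconvolution [6], and its square is the rate obtained in [1].

**6. Two applications.** A density $h$ on $(0,\infty)$ is $k$-monotone if it is a mixture of the kernels
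$$K(y,x)=kx^{-k}(x-y)^{k-1}1\{y\le x\}.$$
The next result is the limit theorem proposed in [4] for the maximum likelihood estimator, with no hypothesis on splines.

COROLLARY 6.1. *Let $k\ge1$. Let $h$ be a $k$-monotone density that is $C^k$ near $x_0>0$, with $h^{(k)}(x_0)\neq0$. Then, jointly for $j=0,\dots,k-1$,*
$$n^{(k-j)/(2k+1)}\big(\hat h^{(j)}-h^{(j)}\big)(x_0)\ \xrightarrow{\ d\ }\ \big(h(x_0)^{k-j}\,|h^{(k)}(x_0)|^{2j+1}\big)^{1/(2k+1)}\,w_k^{(j)}(0).$$
*All these limits are nondegenerate.*

Our second application is deconvolution on $E=[0,\infty)$, with $K(y,x)=g(y-x)1\{y\ge x\}$. Let $F$ and $\hat F$ be the distribution functions of $f$ and $\hat f$.

THEOREM 6.2. *Let $g$ be a positive smooth density on $[0,\infty)$ such that $|g^{(j)}|\le C_jg$ for all $j$ and $\int g^{1/3}<\infty$. Let $F$ have bounded support, and a continuous positive density near $x_0>0$. Then*
$$n^{1/3}\big(\hat F(x_0)-F(x_0)\big)\ \xrightarrow{\ d\ }\ \Big(\frac{4f(x_0)h(x_0)}{g(0)^2}\Big)^{1/3}Z .$$

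This is the limit conjectured in [10] for a kernel whose only jump is at the origin. The kernel need not be decreasing, and the estimator uses no knowledge of the support of $F$.

**7. Conclusions.** For elliptic problems with a bounded kernel, the unpenalized maximum likelihood estimator has a universal local law at the scale $t^{-1/(2\nu+d)}$. In the periodic setting it is asymptotically linear and Gaussian at all coarser scales, so regularization can be postponed until after the likelihood has been maximized.

Several cases are not covered. For unbounded kernels, such as the logarithmic potential used in [1], the continuum likelihood is unbounded, and the same is true of the Radon transform. Gaussian kernels have no finite order. Kernels with several jumps violate (c), so the conjecture of [10] is not settled here in its full generality. Finally, we prove that $\mu$ is singular, but not that it is purely atomic.

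## APPENDIX: PROOFS OF THE MAIN RESULTS

Constants $C$ and $c$ may change from line to line. They do not depend on $t$, on the scale or on the data.

PROOF OF LEMMA 2.1. Along each ray, $L$ is largest when $m(E)=Y(E)$. By (a), $L$ is upper semicontinuous on the vaguely compact set $\{m(E)\le Y(E)\}$, so a maximizer exists. Differentiating in the direction of a point mass gives $u\ge0$. Also $\int u\,d\hat f=\hat f(E)-Y(E)=0$.

Put $\phi_m=(Km-h)/(Km+h)$ and $\hat\phi=\phi_{\hat f}$, and let
$$Q=\frac{(\hat h-h)^2}{\hat h(\hat h+h)},\qquad\Delta^2=\int\frac{(\hat h-h)^2}{\hat h+h}\,dy .$$
We have the identities
$$h/\hat h=1-2\hat\phi+Q,\qquad2\hat\phi h=\hat h-h-\frac{(\hat h-h)^2}{\hat h+h}.\tag{A.1}$$
Since $\int u\,df=\int h\,dr$ and $\int\hat h=Y(E)$, they give
$$\int u\,df+\int Q\,dY+\Delta^2=2\int\hat\phi\,d(Y-h).\tag{A.2}$$

If $m'\to m$ vaguely with bounded mass, then $Km'(y)\to Km(y)$ unless $y$ is an atom of $m$. By compactness and dominated convergence, the class $\{\phi_m:m(E)\le C\}$ has finite bracketing numbers in $L^1(h)$. The right side of (A.2) therefore tends to zero. Hence $\int u\,df\to0$ and $\|\hat h-h\|_1\to0$, and injectivity gives $\hat f\to f$ vaguely.

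On compact subsets of $O_1$, the functions $\hat h$ are equicontinuous in the continuous case. In the jump case, one of the functions $\pm\hat h(y)+Cy$ is nondecreasing there, and $h$ is Lipschitz. In both cases $L^1$ convergence implies local uniform convergence. □

We now take $x_0=0$. Fix $\rho_0<1$ such that $B_{5\rho_0}\subset O_1$, and such that $|f-f_0|\le f_0/4$ and $|h-h_0|\le h_0/4$ on $B_{5\rho_0}$.

We use the standard pseudodifferential calculus [18]. An operator of order $m$ loses $m$ derivatives in the Sobolev and Hölder–Zygmund scales, and its commutator with a smooth function has order $m-1$. For $m>0$, the derivatives of order $j$ of its kernel are $O(|x-y|^{-d-m-j})$. Elliptic operators have two-sided parametrices. Each such bound depends on finitely many symbol seminorms and on the ellipticity constants. We also use that $H^\sigma$, for $\sigma>d/2$, is an algebra in which functions bounded away from zero have reciprocals of controlled norm.

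Let $P$ be a real parametrix of $K$ on $O$. We take the given differential operator in Theorem 4.1(ii), and $K^{-1}$ in Theorem 5.1. Fix an even $\theta\in C_c^\infty(B_{1/100})$ that equals one near the origin. Let $P_\rho$ have kernel $P(x,y)\theta((x-y)/\rho)$, and define $p_R(D)$ from $p(D)$ in the same way.

To *view at scale $\rho$* means to use the variable $z=x/\rho$, with measures rescaled like densities. Let $A=A_\rho$ be $\rho^\nu P_\rho$ viewed at scale $\rho$, and put $A_0=p_1(D)$.

LEMMA A.1. *The following statements hold uniformly in $\rho\le\rho_0$.*

(i) *On $B_3$, the $A_\rho$ form a bounded, uniformly elliptic family of order $\nu$. As $\rho\to0$, $A_\rho\to A_0$ and $A_\rho^*\to A_0^*$ on test functions. In the jump case, $A=c(z)\,d/dz+A'$, where $c$ is smooth, $|c|$ is bounded below, and $A'$ is bounded on $L^2$.*

(ii) *Viewed at scale $\rho$, the kernel of $\rho^\nu(P_\rho-P_{\rho/2})$ has bounded derivatives of all orders.*

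(iii) *For $\rho\in[\rho_0/2,\rho_0]$ we have, on $B_{2\rho_0}$,*
$$P_\rho Km=m+\int s_1(\cdot,x)\,m(dx),\qquad P_\rho^*K^*r=r+\int s_2(\cdot,y)\,r(dy).$$
*All derivatives of $s_1$ and $s_2$ in the first argument and in $\rho$ are bounded by $C$ and by $Ch(y)$, respectively.*

(iv) *There is an integer $N>\nu$ such that, at scale $\rho$,*
$$\|A(h\psi)\|_{L^\infty(B_{0.9})}\le C\|\psi\|_{C^N(B_1)}.$$

PROOF. At scale $\rho$, the symbol of $\rho^\nu P$ has derivatives $\partial_z^\alpha\partial_\zeta^{\alpha'}$ bounded by $C\rho^{|\alpha|}(\rho+|\zeta|)^{\nu-|\alpha'|}$. Its modulus is at least $c|\zeta|^\nu$ for $|\zeta|\ge C$, and it tends to $p(\zeta)$ as $\rho\to0$. Truncating the kernel convolves this symbol with a multiple of the Fourier transform of $\theta$. The part of the symbol near $\zeta=0$ becomes uniformly Schwartz. The remaining part changes by a uniformly smoothing symbol, because $\theta=1$ near the origin. This proves (i). In the jump case we use that $P$ is a first-order differential operator plus an operator of order zero.

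The kernel estimate gives (ii). For (iii), split $m$ and $r$ with a cutoff that is supported in $O$ and equals one on $O_2$. Use the parametrix property and (d) on the inner part, and (c) on the outer part.

By (iii), $P_{\rho_0}h$ is bounded. By the kernel estimate, $|(P_{\rho_0}-P_\rho)h|\le C\rho^{-\nu}$. Hence $Ah$ is bounded. Since $f$ is locally bounded, $h$ has Hölder–Zygmund regularity $\nu$ near the origin. Now (iv) follows from $A(h\psi)=\psi Ah+[A,\psi]h$, as the commutator has order $\nu-1$. □

Applying a parametrix, we obtain from (i) the interior estimate
$$\|v\|_{H^{s+\nu}(B_a)}\le C\big(\|Av\|_{H^s(B_{a+0.05})}+\|v\|_{L^1(B_1)}\big),\qquad a\le0.85,\tag{A.3}$$
and the same estimate for $A^*$. Fix $\omega\in C_c^\infty(B_{0.6})$ with $0\le\omega\le1$ and $\omega=1$ on $B_{1/2}$.

LEMMA A.2. *For every $\varepsilon>0$ and $0\le\rho\le\rho_0$ there are linear operators $T$ and $S$, with values supported in $B_{0.7}$, such that*
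$$\omega Av=A(\omega v+Tv)+Sv,$$
$$\|Tv\|_2\le\varepsilon\|v\|_{L^2(B_1)},\qquad\|Tv\|_{H^{s+1}}\le C_s\|v\|_{H^s(B_{0.8})},\qquad\|Sv\|_\infty\le C_\varepsilon\|v\|_{L^2(B_1)}.$$

PROOF. Choose a parametrix $\Pi$ whose kernel is supported within distance $1/100$ of the diagonal. Then $A\Pi=I-S_0$, with $S_0$ uniformly smoothing. The operator $T_0=\Pi[\omega,A]$ has order $-1$. Let $J$ be a mollifier, and set
$$T=(I-J)T_0,\qquad S=S_0[\omega,A]+AJT_0 .$$
Then $AT+S=[\omega,A]$, and $S$ is smoothing. The norm of $I-J$ from $H^1$ to $L^2$ tends to zero with the width of $J$, which gives the first bound. □

From now on the scales are $\rho=R\delta\le\rho_0$, with $R=1,2,4,\dots$. Let $\bar\rho$ be the largest of them. Let $\xi=\xi_\rho$ be $\rho^{-\nu}(Y-h)$ viewed at scale $\rho$.

In the continuous case, fix $\sigma$ with $d/2<\sigma<\nu-d/2$, and put $\mathcal X=H^\sigma$. In the jump case, let $\mathcal X$ be the algebra of functions of bounded pointwise variation, normed by the supremum plus the variation.

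LEMMA A.3. *There are $\gamma\in(\beta,\beta+1/3]$ and random variables $M=M_t\ge1$, with $M=O_P(1)$, such that*
$$|\langle\xi_\rho,\varphi\rangle|\le M\big(R^{-\gamma/2}\|\varphi\|_2+R^{-\gamma}\|\varphi\|_{\mathcal X}\big)\tag{A.4}$$
*for all scales and all $\varphi\in\mathcal X$ supported in $B_{0.9}$.*

PROOF. For fixed $\varphi$ supported in $B_1$, the variance of $\langle\xi,\varphi\rangle$ is at most $CR^{-2\beta}\|\varphi\|_2^2$. We claim that, for some $c\in(0,1/3]$ and variables $Z_R\geq0$ with $\mathbb EZ_R\le C$,
$$|\langle\xi,\varphi\rangle|\le Z_RR^{-\beta}\big(R^{1/4}\|\varphi\|_2+R^{-2c}\|\varphi\|_{\mathcal X}\big).$$
Since $\beta\ge3/2$, the lemma then follows with $\gamma=\beta+c$ and $M=1+\sum_RR^{-c}Z_R$.

In the continuous case, take $d/2<\sigma_0<\sigma$ and a cutoff $\chi\in C_c^\infty(B_1)$ that equals one on $B_{0.9}$. The variance bound gives $\mathbb E\|\chi\xi\|^2_{H^{-\sigma_0}}\le CR^{-2\beta}$. Now use
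$$\|\varphi\|_{H^{\sigma_0}}\le C\big(\Lambda^{\sigma_0}\|\varphi\|_2+\Lambda^{\sigma_0-\sigma}\|\varphi\|_{H^\sigma}\big)$$
with $\Lambda^{\sigma_0}=R^{1/4}$.

In the jump case, divide $B_1$ into $\Lambda=\lceil R^{1/2}\rceil$ equal intervals $I$. Subtracting from $\varphi$ its mean on each interval and integrating by parts, we get
$$|\langle\xi,\varphi\rangle|\le\|\varphi\|_2\Big(\sum_I\frac{\xi(I)^2}{|I|}\Big)^{1/2}+C\|\varphi\|_{\mathcal X}\max_I\sup_{I'\subset I}|\xi(I')|,$$
where $I'$ ranges over intervals. The first random factor has mean at most $C\Lambda^{1/2}R^{-\beta}$. The expected number of observations in each $I$ is bounded below. Conditioning on this number and applying the Dvoretzky–Kiefer–Wolfowitz inequality gives
$$\mathbb E\sup_{I'\subset I}|\xi(I')|^4\le C\Lambda^{-2}R^{-4\beta}.$$
The maximum over $I$ therefore has mean at most $C\Lambda^{-1/4}R^{-\beta}$. □

We next rewrite the likelihood equations at scale $\rho$, absorbing the influence of larger scales into reference functions. Define
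$$q_\rho=P_\rho^*u+Y/\hat h,\qquad f_\rho=\hat f-P_\rho(\hat h-h/q_\rho).$$
By Lemma A.1, $q_\rho$ is a smooth function, and $f_\rho$ is a bounded function wherever $q_\rho$ stays positive nearby.

In the next lemma, $\mu$, $w$ and $U$ denote $\hat f$, $\rho^{-\nu}(\hat h-h/q_\rho)$ and $\rho^{-2\nu}u$, all viewed at scale $\rho$. The definitions and (2.1) give the exact system
$$Aw=\mu-f_\rho,\qquad A^*U=(q_\rho w-\xi)/\hat h,\qquad U\ge0,\qquad U\mu=0.\tag{A.5}$$
Put
$$a_\rho=\int_{B_1}(U+w^2)\,dz .$$
Call the scale $\rho$ *good* if, viewed at that scale,

- $h_0/2\le\hat h\le2h_0$ on $B_1$;
- $\|q_\rho-1\|_{C^N(B_1)}\le1/2$;
- $|f_\rho-f_0|\le f_0/2$ on $B_{0.9}$;
- $a_\rho\le\eta$.

LEMMA A.4. *If the constant $\eta$ is small enough, then at every good scale*
$$\mu(B_{0.85})+\|w\|_{\mathcal X(B_{0.8})}+\|1/\hat h\|_{\mathcal X(B_{0.8})}\le C,\tag{A.6}$$
$$\|q_{\rho/2}-q_\rho\|_{C^N(B_{0.9})}\le C\rho^\nu a_\rho,\qquad\|f_{\rho/2}-f_\rho\|_{L^\infty(B_{0.45})}\le C\sqrt{a_\rho},\tag{A.7}$$
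$$a_{\rho/2}\le2^{-\gamma}a_\rho+CM^2R^{-\gamma}.\tag{A.8}$$

PROOF. Write $a=a_\rho$. Since $\mu\ge0$, testing the first equation of (A.5) with a cutoff bounds $\mu(B_{0.85})$. In the continuous case, finite measures belong to $H^{\sigma-\nu}$, so (A.3) bounds $w$ in $\mathcal X$. In the jump case we use $cw'=\mu-f_\rho-A'w$ instead. By (b), the value of $w$ at a jump is one of its one-sided limits, so this controls the pointwise variation. As $\hat h=h/q_\rho+\rho^\nu w$, (A.6) follows.

Next, $q_{\rho/2}-q_\rho=-(P_\rho-P_{\rho/2})^*u$, and Lemma A.1(ii) gives the first bound in (A.7). Consequently
$$h/q_{\rho/2}-h/q_\rho=\rho^\nu h\psi,\qquad\|\psi\|_{C^N(B_{0.9})}\le Ca .$$
The second bound in (A.7) follows from Lemma A.1(ii) and (iv), because
$$f_{\rho/2}-f_\rho=(P_\rho-P_{\rho/2})(\hat h-h/q_\rho)+P_{\rho/2}(\rho^\nu h\psi).$$
We also obtain
$$a_{\rho/2}\le C\int_{B_{1/2}}(U+w^2)+Ca^2.\tag{A.9}$$

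Put $v=\omega w+Tw$. Integrate the first equation of (A.5) against $\omega U$. Lemma A.2 and the second equation give
$$0=\int\omega U\,d\mu=\int\omega Uf_\rho+\int\frac{q_\rho}{\hat h}\,wv-\langle\xi,v/\hat h\rangle+\int U\,Sw.\tag{A.10}$$
In the continuous case the transposition of $A$ is valid because $v\in H^\sigma$ and, by (A.3), $U\in H^{\nu-\sigma}_{\rm loc}$. Both exponents exceed $d/2$.

In the jump case we use the Leibniz rule for functions of bounded variation, with $U$ and $v$ replaced at their jumps by the means of their one-sided limits. The observations are distinct, so the jumps of $U$ are at most $C/(t\rho^2)\le CR^{-3}$. Thus (A.10) holds with $O(R^{-3})$ in place of zero, and this error is $O(R^{-\gamma})$.

By (A.6), $\|v/\hat h\|_{\mathcal X}\le C$, and clearly $\|v/\hat h\|_2\le C\sqrt a$. Since $f_\rho$ and $q_\rho/\hat h$ are bounded below, (A.4) and (A.10) give
$$\int_{B_{1/2}}(U+w^2)\le C\varepsilon a+C_\varepsilon a^{3/2}+CM\big(R^{-\gamma/2}\sqrt a+R^{-\gamma}\big).$$
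Insert this in (A.9) and apply Young's inequality. Choosing first $\varepsilon$ and then $\eta$ small gives (A.8). □

LEMMA A.5. *Let $R_0=C_0M^{2/\gamma}$, with $C_0$ large. With probability tending to one, all scales with $R\ge R_0$ are good, and uniformly over these scales*
$$a_\rho\le(\rho/\bar\rho)^\gamma a_{\bar\rho}+CM^2R^{-\gamma},\tag{A.11}$$
$$\|f_\rho-f\|_{L^\infty(B_{0.9})}\le o_P(1)+CMR^{-\gamma/2},\qquad\|q_\rho-1\|_{C^N(B_1)}=o_P(1).\tag{A.12}$$

PROOF. Consider first $\rho=\bar\rho$. By Lemma A.1(iii),
$$q_{\bar\rho}=1+\int s_2(\cdot,y)\,r(dy).\tag{A.13}$$
Since $\int h\,dr=\int u\,df\ge0$, we have $\int h\,d|r|\le2\int h$. So $q_{\bar\rho}$ is bounded in $C^{N+1}$. By Lemma 2.1, $u\to0$ in $L^1(O)$ and $Y/\hat h\to1$ vaguely on $O_1$. Hence $q_{\bar\rho}\to1$ as a distribution, and therefore in $C^N$. It follows that $a_{\bar\rho}\to0$.

Furthermore,
$$f_{\bar\rho}-f=-(P_{\bar\rho}K-I)(\hat f-f)+P_{\bar\rho}\big(h(1/q_{\bar\rho}-1)\big).$$
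The first term is bounded in $C^1$ and tends to zero as a distribution, so it tends to zero uniformly. The second tends to zero by Lemma A.1(iv). All these limits hold in probability.

Now descend through the scales. As long as the preceding scales are good, (A.8) gives (A.11), and so
$$\sum_{\rho'\ge\rho}\sqrt{a_{\rho'}}\le C\big(\sqrt{a_{\bar\rho}}+MR^{-\gamma/2}\big),\qquad\sum_{\rho'\ge\rho}\rho'^{\,\nu}a_{\rho'}\le C\big(a_{\bar\rho}+M^2\delta^\nu\big).$$
Summing (A.7) gives (A.12). If $C_0$ is large and $R\ge R_0$, these bounds show that $\rho$ is good. □

The next lemma is deterministic.

LEMMA A.6. *Two solutions of (3.1)–(3.2) with the same $\dot W$ have the same $\mu$ and the same $w$.*

PROOF. Let $m=\mu-\mu'$, $v=w-w'$ and $V=h_0(U-U')$. Then $p(D)v=m$ and $p(D)^*V=v$, so that $V\in H^\nu_{\rm loc}$. The last condition in (3.1) shows that the measure $Vm$ is nonpositive. Put
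$$n(R)=\|v\|_{L^2(B_R)},\qquad n^*(R)=\sup_{j\ge0}2^{-j\beta/2}n(2^jR).$$
The supremum is finite by (3.2).

Set $v_R=R^{d/2}v(R\,\cdot)$, $V_R=R^{d/2-\nu}V(R\,\cdot)$ and $m_R=R^\beta m(R\,\cdot)$. These satisfy the same equations and the same sign condition. Also $\|v_R\|_{L^2(B_1)}=n(R)$, and (3.2) gives
$$\int|V_R|(1+|z|)^{-d-\nu}\,dz=o(1)\qquad\text{as }R\to\infty .$$
The kernel of $p(D)-A_0$ is $O((1+|z|)^{-d-\nu})$. Therefore, on $B_1$,
$$|A_0^*V_R-v_R|=o(1),\qquad|A_0v_R-m_R|\le C\sum_{j\ge0}2^{-j\beta}n(2^jR)\le Cn^*(R).$$
Lemma A.2 now gives
$$0\ge\int\omega V_R\,dm_R\ge n(R/2)^2-\varepsilon n(R)^2-o(1)\,n^*(R).$$
Apply this at $2^{j+1}R$, use $n^*(2^{j+1}R)\le2^{(j+1)\beta/2}n^*(R)$, and take the supremum over $j$ after multiplying by $2^{-j\beta}$. We obtain
$$n^*(R)^2\le2^\beta\varepsilon\,n^*(R)^2+o(1)\,n^*(R).$$
With $\varepsilon=2^{-\beta-1}$, this shows that $n^*(R)\to0$. Since $n$ is nondecreasing, $v=0$, and then $m=0$. □

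PROOF OF THEOREMS 3.1 AND 4.1.

*Centering.* Let $\rho_*$ be the largest scale not exceeding $\sqrt\delta$, and put $\tilde h=h/q_{\rho_*}$. Let $\tilde w_t$, $U_t$ and $\xi_t$ be $\delta^{-\nu}(\hat h-\tilde h)$, $\delta^{-2\nu}u$ and $\delta^{-\nu}(Y-h)$, viewed at scale $\delta$. We set $\tilde w_t=0$ outside $B_{\rho_*/\delta}$ and on the exceptional event of Lemma A.5.

For $R_0\delta\le\rho\le\rho_*$ we have $\rho\le1/R$, so (A.11) gives $a_\rho\le CM^2R^{-\gamma}$. Since $\gamma>\nu$, summing (A.7) gives
$$\|q_\rho-q_{\rho_*}\|_{C^N(B_1)}\le CM^2\rho^\nu R^{-\gamma}$$
at scale $\rho$. Let $P^R$ be $\delta^\nu P_\rho$ viewed at scale $\delta$. By (A.5), (A.12) and Lemma A.1(iv), for each fixed $R$ and on the event $R\ge R_0$,
$$\int_{B_R}(U_t+\tilde w_t^2)\le CM^2R^{2\beta-\gamma},\tag{A.14}$$
and, on $B_{0.8R}$,
$$\begin{aligned}|P^R\tilde w_t-\mu_t+f_0|&\le o_P(1)+CMR^{-\gamma/2},\\|(P^R)^*U_t-(q_\rho\tilde w_t-\xi_t)/\hat h|&\le CM^2R^{\nu-\gamma}.\end{aligned}\tag{A.15}$$
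On this ball $q_\rho\to1$ and $1/\hat h\to1/h_0$ in $\mathcal X$, by (A.6) and (A.12).

*Tightness.* Since $t\delta^d\to\infty$, the central limit theorem and the variance bound show that $\xi_t$ converges in law to $\sqrt{h_0}\,\dot W$ in $H^{-s}_{\rm loc}$, for every $s>d/2$. By (A.6), $\mu_t$ is vaguely tight and $\tilde w_t$ is tight in $L^2_{\rm loc}$.

In the continuous case, (A.3) shows that $\tilde w_t$ is tight in $H^s_{\rm loc}$ for every $s<\nu-d/2$. It also bounds $U_t$ in $H^{\nu-\sigma}_{\rm loc}$, so $U_t$ is tight for local uniform convergence.

In the jump case, (A.3) bounds $U_t$ in $L^2_{\rm loc}$. Lemma A.1(i) then shows that $(cU_t)'-\xi_t/\hat h$ is bounded in $L^2_{\rm loc}$. By (A.4) and Donsker's theorem, the primitive of $\xi_t/\hat h$ converges in law, locally uniformly, to a multiple of Brownian motion. Thus $U_t$ is within $o_P(1)$, locally uniformly, of a tight family of continuous functions.

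*Identification.* Take a subsequence along which $(\xi_t,\mu_t,\tilde w_t,U_t,M)$ converges in law, and pass to an almost surely convergent representation. The limit satisfies $U\ge0$ and $\int U\,d\mu=0$. It satisfies (3.2) by (A.14), since $2\beta-\gamma<\beta$.

Let $t\to\infty$ in (A.15). For all large dyadic $R$ we obtain the equations of (3.1) on $B_{0.8R}$, with $p_R(D)$ in place of $p(D)$ and with errors $O(R^{-\gamma/2})$ and $O(R^{\nu-\gamma})$. Letting $R\to\infty$ and using (3.2) gives (3.1).

Couple two subsequential limits so that they share $\dot W$ and are conditionally independent given it. By Lemma A.6 they have the same $(\mu,w)$. Hence $(\mu,w)$ is a measurable function of $\dot W$, and the whole family $(\mu_t,\tilde w_t)$ converges in law to it. This proves Theorem 4.1(i), together with existence and uniqueness in Theorem 3.1.

*Properties of the limit.* By uniqueness, the map from $\dot W$ to $(\mu,w)$ commutes with translations. This gives stationarity and ergodicity. For a test function $\varphi$, (3.1) and (3.2) give $R^{-d}\langle\mu-f_0,\varphi(\cdot/R)\rangle\to0$. By the ergodic theorem, $\mu$ has mean intensity $f_0$.

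Let $\chi$ be an even smooth cutoff that equals one near the origin. Consider the stationary Gaussian field $\Gamma=(1-\chi(D))(p(D)^*)^{-1}\dot W$. By (3.1), the function $V=\sqrt{h_0}\,U+\Gamma$ satisfies $p(D)^*V\in L^2_{\rm loc}$, so $V\in H^\nu_{\rm loc}$.

Let $\nabla_s^N$ be the $N$th difference with step $s$ in the first coordinate, and fix a ball $B$. Then $\|\nabla_s^NV\|_{L^2(B)}=O(s^\nu)$, whereas $\nabla_s^N\Gamma(z)$ has standard deviation at least $cs^{\nu-d/2}$. Comparing both with $s^{\nu-d/4}$ shows that the measure of $\{z\in B:\nabla_s^NU(z)=0\}$ tends to zero in probability as $s\to0$. By continuity of translations in $L^1$, its lower limit is at least the measure of $B\cap\{U=0\}$. So the closed set $\{U=0\}$, which carries $\mu$, is Lebesgue null.

*Part* (ii). Here $P_\rho=P$ and $P^*u=r$ on $O$. Thus $q_\rho=1$ and $\tilde h=h$. In the continuous case the remaining assertions follow from Sobolev embedding. In the jump case, one of the functions $\pm w_t(z)+Cz$ is nondecreasing. Convergence in $L^2_{\rm loc}$ then implies convergence at the continuity points of $w$, and by stationarity the origin is almost surely such a point. □

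We record a second way to remove the centering. Suppose that
$$a_{\bar\rho}=O_P(\delta^\gamma),\qquad\|q_{\bar\rho}-1\|_{L^\infty(B_1)}=o_P(\delta^\nu).\tag{A.16}$$
Then (A.11) gives $a_\rho\le O_P(1)R^{-\gamma}$ at all scales with $R\ge R_0$. Summing (A.7) gives $q_{\rho_*}-1=o_P(\delta^\nu)$ uniformly on $B_{\rho_*}$. Hence $w_t-\tilde w_t\to0$ locally uniformly. If the second bound in (A.16) holds in $C^N$, the same is true of the derivatives of order less than $\nu$.

PROOF OF THEOREM 5.1. Since $K$ is onto, no row $K(y,\cdot)$ vanishes almost everywhere. So $h>0$, and (a)–(d) hold at every point. Thus $\hat h\to h$ uniformly, and $\hat h$ is bounded in $\mathcal X(\mathbb T^d)$ in probability. From $\int\hat h\,dr=0$ we get
$$\int uf+\int\frac{(\hat h-h)^2}{\hat h}=\int\frac{\hat h-h}{\hat h}\,d(Y-h).$$
Apply (A.4) at the top scale, with a finite partition of unity. This gives
$$\|u\|_1+\|\hat h-h\|_2^2=O_P(\delta^\gamma).\tag{A.17}$$
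Since $q_{\bar\rho}-1=(P_{\bar\rho}-K^{-1})^*u$, and this operator has a smooth kernel, $q_{\bar\rho}-1$ is $O_P(\delta^\gamma)$ in $C^N$. So (A.16) holds, and the first assertion follows.

We also obtain $|q_\rho-1|\le O_P(1)\rho^\nu R^{-\gamma}$ on $B_\rho$, uniformly over $R\ge R_0$. Let $\varphi$ be bounded in $C^N$ and supported in $B_{1/2}$. Use the identities $\hat h-Y=\hat h(P_\rho^*u+1-q_\rho)$ and $\hat h=h/q_\rho+\rho^\nu w$. In the notation of (A.5),
$$\rho^{-\nu}\langle\hat h-Y,\varphi\rangle=\langle U,A(h\varphi/q_\rho)\rangle+\rho^\nu\langle q_\rho w-\xi,\varphi w/\hat h\rangle+\rho^{-\nu}\langle1-q_\rho,\hat h\varphi\rangle.\tag{A.18}$$
By Lemma A.1(iv), (A.4) and (A.6), each term is at most $O_P(1)R^{-\gamma}$, uniformly over these scales.

Similarly, let $\varphi$ be bounded in $C^N(\mathbb T^d)$. Then $K^{-1}(h\varphi)=\varphi f+[K^{-1},\varphi]h$ is bounded, and (A.4) and (A.17) give
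$$\int\varphi\,d(\hat h-Y)=\int u\,K^{-1}(h\varphi)+\int\varphi\,(\hat h-h)\,dr=O_P(\delta^\gamma).\tag{A.19}$$

The vaguelette $v_b=(K^*)^{-1}\psi_b$ satisfies $|\partial^\alpha v_b(x)|\le C(b+|x|)^{-d-\nu-|\alpha|}$. A dyadic partition of unity therefore gives
$$v_b=\varphi_\infty+\sum_{b\le\rho\le\bar\rho}\rho^{-d-\nu}\varphi_\rho(\cdot/\rho),$$
with $\varphi_\rho$ as in (A.18) and $\varphi_\infty$ as in (A.19). The remainder in (5.1) equals $\int v_b\,d(\hat h-Y)$. Summing the geometric series proves (5.1).

Finally, $b^{d+\nu}v_b(b\,\cdot)\to p(D)^*\psi$ pointwise, with the bound $C(1+|z|)^{-d-\nu}$. Since $tb^d\to\infty$, Lindeberg's theorem gives (5.2). □

PROOF OF COROLLARY 6.1. Conditions (a) and (b) hold with $\nu=k$ and $d=1$. The operator $P=(x^k/k!)(-d/dx)^k$ satisfies $KP\varphi=\varphi$ and $f=Ph$, so (d) holds. In the second part of (c), the derivatives vanish unless $y$ lies to the left of $O_2$, and there $h(y)\ge h_0$. The first part of (c) is immediate.

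Apply Theorem 4.1(ii) and (3.3), with $\kappa f_0=|h^{(k)}(x_0)|$. This covers $j\le k-2$. For $j=k-1$, the function $(-1)^kw_t^{(k-1)}(z)+Cz$ is nondecreasing, so it converges at the continuity points of its limit. The origin is almost surely one of them.

If $w_k^{(j)}(0)$ were degenerate, stationarity would make $w_k^{(j)}$ constant. Then $\mu^\circ$ would be Lebesgue measure, contrary to Theorem 3.1. □

PROOF OF THEOREM 6.2. We return to the original coordinates, with $\delta=n^{-1/3}$, and extend $g$ by zero to the left. Let $f$ be supported in $[0,b]$. If $F_m$ is the distribution function of $m$, then
$$Km(y)=g(0)F_m(y)+\int_0^yg'(y-x)F_m(x)\,dx .$$This Volterra equation has a locally bounded resolvent kernel $\varrho$, so
$$F_m(x)=\frac{Km(x)}{g(0)}+\int_0^x\varrho(x-y)Km(y)\,dy.\tag{A.20}$$
In particular $K$ is injective. Since $\log g$ is Lipschitz on $[0,\infty)$, conditions (a)–(d) hold for a small ball $O$. Also $e^{C_1y}Km(y)$ is nondecreasing, and $h\asymp g$ on $[b,\infty)$. Let $I=\{x:F(x)>0\}$. Then $g(\cdot-x)\le Ch$, uniformly for $x$ in compact subsets of $I$.

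*Global rate.* We use two results from [20, Theorem 2.7.5 and Lemma 3.4.2]. First, uniformly bounded monotone functions have $L^2$ bracketing entropy at most $C/\varepsilon$, uniformly over probability measures. Second, for a uniformly bounded class with this entropy and for $\varepsilon\ge n^{-1/3}$,
$$\mathbb E\sup_{\|\phi\|_{L^2(h)}\le\varepsilon}\Big|\int\phi\,d(Y-h)\Big|\le C(\varepsilon/n)^{1/2}.$$

The class $\{\phi_m:m(E)\le1\}$ has this entropy in $L^2(h)$. On $[0,b+1]$, $\phi_m$ is an increasing Lipschitz function of $\sqrt{Km/h}$, so it suffices to bracket the monotone functions $\sqrt{e^{C_1y}Km}$ in $L^2(dy)$. On a later unit interval of $h$-mass $\pi_i$, the function $\phi_m+C_1y$ is nondecreasing, and we use brackets of size $\varepsilon\pi_i^{1/6}$. The total entropy is at most $C(1+\sum_i\pi_i^{1/3})/\varepsilon$, and the sum is finite.

Since $\|\hat\phi\|_{L^2(h)}\le\Delta$, dyadic peeling in (A.2) gives
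$$\int u\,df+\int Q\,dY+\Delta^2=O_P(\delta^2).\tag{A.21}$$
Put $\lambda_n=2\hat\phi/\delta$, which is bounded in $L^2(h)$ in probability. By (A.1) and (A.21), $(\hat h-h)/\delta=\lambda_nh+o_P(1)$ in $L^1$. The same relations give
$$\delta^{-1}\int sh\,dr=\int s\lambda_nh\,dy+o_P(1),\tag{A.22}$$
uniformly over any bounded class of functions $s$ with polynomial bracketing numbers. Here we use that the products $s\phi_m$ have entropy $O(1/\varepsilon)$, so their empirical process is $O_P(n^{-1/2})$. This applies to $s=s_2(x,\cdot)/h$. It also applies to $s=g(\cdot-x)/h$ with $x$ in a compact subset of $I$, because $e^{-C_1x}g(y-x)$ decreases in $x$. Both classes are precompact in $L^2(h)$.

*The weak limit vanishes.* We claim that $\lambda_n\to0$ weakly in $L^2(h)$, in probability. It suffices to consider a sequence of samples along which the preceding bounds hold with fixed constants, and to show that every weak limit $\lambda$ is zero.

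By (A.22), $u/\delta$ converges locally uniformly on $I$ to
$$V(x)=\int_x^\infty g(y-x)\lambda(y)\,dy\ \ge0 .$$
By (A.21), $V$ vanishes on $I\cap\operatorname{supp}f$. Hence $V$ vanishes at every finite endpoint of a component of $\Omega=\{x\in I:V(x)>0\}$.

By (A.20), $(\hat F-F)/\delta$ converges weakly in $L^1_{\rm loc}$ to a function $\Phi$ that satisfies
$$\lambda h=g(0)\Phi+g'*\Phi,$$
where $g'$ is the classical derivative on $[0,\infty)$. This function vanishes off $I$ and is nondecreasing on $(b,\infty)$. By (2.1), neither $\hat f$ nor $f$ charges a given compact subset of $\Omega$ when $n$ is large. So $\Phi$ is constant on each component of $\Omega$.

Fix $b'>b$. Integration by parts gives $\lambda h=v_1+v_2$, where
$$v_1=g(0)\Phi1_{[0,b')}+g'*(\Phi1_{[0,b')})+\Phi(b')g(\cdot-b'),\qquad v_2=\int_{(b',\infty)}g(\cdot-x)\,d\Phi(x)\ge0 .$$
Monotonicity of $e^{C_1y}h$ gives $\int_0^xh\le Ch(x)$ for $x\le b'$. By (A.20) and the Cauchy–Schwarz inequality, $|\Phi|\le C(|\lambda|h+\sqrt h)$ on $[0,b']$. Hence all three terms of $v_1$, with absolute values taken inside the convolution, belong to $L^2(1/h)$. So does $v_2=\lambda h-v_1$.

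We may therefore apply Fubini's theorem. Since $V'(x)=-g(0)\lambda(x)-\int_x^\infty g'(y-x)\lambda(y)\,dy$, we find
$$\int\lambda^2h=-\int_{I\cap[0,b']}\Phi V'\,dx+\Phi(b')V(b')+\int_{(b',\infty)}V\,d\Phi .$$
The last integral is zero, because $d\Phi$ does not charge $\Omega$. Off $\Omega$ we have $V'=0$ almost everywhere. Each component of $\Omega$ contributes zero to the first integral, except a component containing $b'$, whose contribution cancels the middle term. Thus $\lambda=0$.

*Conclusion.* By (A.13) and (A.22), $q_{\bar\rho}-1=o_P(\delta)$ uniformly. By (A.21), $a_{\bar\rho}=O_P(\delta^2)$, and $\gamma\le2$. So (A.16) holds, and $w_t(0)$ converges in law to $w(0)$. Finally, (A.20) and the weak convergence of $\lambda_n$ give
$$\hat F(x_0)-F(x_0)=\frac{\hat h(x_0)-h(x_0)}{g(0)}+o_P(\delta).$$
The result follows from (3.3), with $p^\circ(D)=d/dz$ and $\kappa=g(0)$. □
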